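\documentclass{article}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}

\numberwithin{equation}{subsection}

\newcommand{\SM}{\mathcal M}
\newcommand{\OM}{\overline{\mathcal M}}
\newcommand{\SO}{\mathcal O}
\newcommand{\rat}{\dashrightarrow}
\newcommand{\age}{\operatorname{age}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title{Rational Fibrations of the Moduli Space of Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Write $M_{g,n}$ for the moduli space of smooth complex curves of genus $g$ with $n$ ordered marked points, and $M_g$ for $M_{g,0}$. Throughout, $g\ge3$. This paper establishes a birational counterpart of the theorem of Gibney, Keel and Morrison \cite{GKM} that a nonconstant morphism from $\overline M_{g,n}$ onto a projective variety is a forgetful map followed by a generically finite map. Their argument studies the nef divisor obtained by pulling back an ample one. For holomorphic maps between the open moduli orbifolds, rigidity goes back to Royden \cite{Ro}. Extending \cite{AAS}, De Pool and Souto \cite{DS} showed that a nonconstant such map from genus $g\ge4$ to genus at most $3\cdot2^{g-3}$ is forgetful. That argument studies the induced homomorphism of mapping class groups.

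A rational map supplies neither a nef divisor nor a homomorphism, and much less is known about such maps. Farkas asked for a birational form of Royden's theorem (\cite{Fa06}, Question 4.6) and studied non-dominant rational maps from $M_g$ to moduli spaces of higher genus \cite{Fa10}. Dolgachev \cite{Do} gave dominant self-maps in genus at most three. Since every variety dominates projective spaces, a classification must restrict the target. We take the target to be of general type. This includes $M_h$ for all $h\ge22$ (\cite{HM}, \cite{EH}, \cite{FJP}). The closest earlier result we know is the recent lower bound \cite{Cov} for the covering genus of $M_h$, which excludes a dominant map $M_{g,n}\rat M_h$ when $g\le(1-\epsilon)h$ and $h$ is large. To our knowledge it was open whether, in large genus, $M_g$ can dominate $M_{g-1}$ or be birational to a product.

Our main result is the following.

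\begin{thmA}
Let $f:M_{g,n}\rat Y$ be a dominant rational map to a variety of general type of positive dimension. Then $f=F\circ\pi$, where $\pi:M_{g,n}\to M_{g,k}$ forgets $n-k\ge0$ of the points, and either
\begin{enumerate}
\item[(i)] $F$ is generically finite, or
\item[(ii)] $k=0$ and $\dim Y=3g-4$.
\end{enumerate}
For all sufficiently large $g$ only (i) occurs. If $n=0$, it suffices to assume that $Y$ has positive Kodaira dimension.
\end{thmA}

\begin{thmB}
Let $h\ge22$ and let $f:M_{g,n}\rat M_{h,m}$ be dominant. Then $g\le h$, and $g=h$ once $h$ exceeds an absolute constant. When $g=h$ and $m\ge1$, the map $f$ forgets $n-m$ points and relabels the rest. When $g=h$ and $m=0$, it is the forgetful map followed by a birational self-map of $M_g$.
\end{thmB}

In particular, for $g\ge22$ the space $M_g$ is not birational to a product of varieties of positive dimension, and no two of the spaces $M_{g,n}$ are birational. We do not decide whether (ii) occurs in the finitely many remaining genera, and we do not classify the generically finite maps in (i).

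The plan of the proof loosely resembles Masur and Wolf's determination of the Weil-Petersson isometry group \cite{MW}. They extend an isometry to the frontier of noded surfaces, whose strata are products of smaller Teichm\"uller spaces. They show that its action there is recorded by discrete data, and then recover the interior from the frontier. We also study a fibration at the frontier. The map $f$ need not extend, but the sheaf $W$ of one-forms vanishing on its fibers does. The discrete data are the integers $b_i$ in the expression $\det W=x\lambda-\sum b_i\delta_i$, one for each topological type of simple closed curve. By sliding a node along one component of a noded curve, we find that $b_i$ can be positive only if $W$ contains every cotangent direction of that component. Hence all $b_i\le0$ unless $W$ has nearly full rank. To return to the interior we use the positivity of $\lambda$, where Masur and Wolf use convexity. It makes $\det W$ big, which the Bogomolov-Sommese theorem forbids. Marked points are handled by an induction over the strata where they collide.

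Several ideas are borrowed. The study of a fibration through $\det W$ is due to Bogomolov \cite{Bo} and Campana \cite{Ca}, and our test curves are those of Harris and Mumford \cite{HM}. Lemma~\ref{frontier} is a relative of the extension theorem of Freitag and Pommerening \cite{FP} for forms on Siegel modular varieties. Lemma~\ref{collide} is a form of Kouvidakis's theorem \cite{Ko} that the diagonal of a symmetric product is extremal. Section~3 uses the Reid-Tai computation as in \cite{HM}; the division into cases at age two appears in \cite{Cov}.

\subsection{Moduli space and its line bundles}

Let $\OM_{g,n}$ be the smooth stack of stable curves and $\SM_{g,n}$ its interior. We write line bundles additively. A line bundle is \emph{big} if the sections of some multiple define a generically finite map. Let $\lambda$ be the Hodge class. The frontier $\Delta=\OM_g\setminus\SM_g$ has normal crossings. Its components are $\Delta_0,\dots,\Delta_{\lfloor g/2\rfloor}$, with classes $\delta_i$, and $\delta=\sum\delta_i$. We use the convention $\Delta_{g-i}=\Delta_i$ for $i\ge1$. The canonical class of $\OM_g$ is $13\lambda-2\delta$. General references are \cite{ACG} and \cite{HMo}. We will use four further facts.

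\begin{enumerate}
\item[(P1)] The group $\operatorname{Pic}(\OM_g)$ is freely generated by $\lambda$ and the $\delta_i$. The group $\operatorname{Pic}(\SM_{g,n})$ is generated by $\lambda$ and the cotangent lines at the marked points \cite{AC}.
\item[(P2)] The class $\lambda$ is pulled back from an ample class on the Satake compactification of $M_g$, whose boundary has codimension at least two. Thus $\lambda$ is big, it has positive degree on complete curves in $M_g$, and any two points of $M_g$ lie on an irreducible complete curve in $M_g$ \cite{HMo}.
\item[(P3)] The infimum of the numbers $s$ for which $s\lambda-\delta$ is effective tends to $0$ as $g\to\infty$. This is a theorem of Bakker and Grushevsky \cite{BG}. Hence for each fixed $t>0$ the class $\lambda-t\delta$ is big when $g$ is large.
\item[(P4)] If $V$ is smooth and projective and $D\subset V$ has simple normal crossings, then a line subsheaf of $\Omega^p_V(\log D)$ has Iitaka dimension at most $p$ (Bogomolov-Sommese; see \cite{EV}, Corollary 6.9).
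\end{enumerate}

Only the assertions about large genus depend on (P3). Put
$$\Omega=\Omega^1_{\OM_g}(\log\Delta).$$
There is a smooth projective $V$ with a generically finite surjection to $\OM_g$ for which the preimage of $\Delta$ has simple normal crossings. Pulling back to $V$ and applying (P4), we see that no line subsheaf of $\bigwedge^p\Omega$ is big when $p<3g-3$.

For marked points we use a different model. Let $X_k$ be the $k$-th fiber power of the universal curve over the locus of curves without automorphisms in $M_g$. It is a smooth variety birational to $M_{g,k}$, and its fiber over $C$ is $C^k$. On $C^k$ let $\omega_j$ be the pullback of $K_C$ from the $j$-th factor, and let $D_{jl}$ be the \emph{diagonal} $x_j=x_l$. A \emph{coordinate curve} is obtained by fixing all coordinates but one. We call a line bundle on $C^k$ \emph{tautological} if it has the form
\begin{equation}\label{taut}
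\sum_jc_j\omega_j+\sum_{j<l}m_{jl}D_{jl},\qquad c_j,m_{jl}\in\mathbb Z .
\end{equation}
The complement of the diagonals in $X_k$ is open in $\SM_{g,k}$. So by (P1), every line bundle on $X_k$ restricts to a tautological one on $C^k$.

\subsection{The frontier and its test curves}

The components of $\Delta$ are the images of the gluing maps $\xi:S\to\OM_g$, where $S$ is $\OM_{g-1,2}$ or $\OM_{i,1}\times\OM_{g-i,1}$. The residue gives an exact sequence
\begin{equation}\label{res}
0\to\Omega^1_S(\log\partial S)\to\xi^*\Omega\to\SO_S\to0 .
\end{equation}
We use three families of complete curves in these strata. Their degrees are standard \cite{HMo}, and those not listed are zero.

For $1\le i\le g-2$, attach a fixed pointed curve of genus $i$ at a moving point of a smooth curve $C$ of genus $g-i$. This gives a curve $\Gamma_i\cong C$ with
$$\delta_i\cdot\Gamma_i=-\deg K_C .$$
Next, identify a fixed point $q$ of a smooth curve $C$ of genus $g-1$ with a moving point. This gives $\Gamma_0\cong C$ with
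$$\delta_0\cdot\Gamma_0=2-2g,\qquad\delta_1\cdot\Gamma_0=1 .$$
Finally, attach a general pencil of plane cubics, along a base point, to a fixed pointed curve of genus $g-1$. This gives $\Gamma_*\cong\mathbb P^1$ with
$$\lambda\cdot\Gamma_*=1,\qquad\delta_0\cdot\Gamma_*=12,\qquad\delta_1\cdot\Gamma_*=-1 .$$
The curves $\Gamma_i$ sweep out a dense subset of $\Delta_i$, and the curves $\Gamma_*$ a dense subset of $\Delta_1$.

To describe $\Omega$ along $\Gamma_i$ we make a definition. On a smooth projective curve consider an extension
\begin{equation}\label{ext}
0\to V\otimes\SO\to E\to A\to0,
\end{equation}
where $V$ is a vector space and $A$ is a line bundle of positive degree. Let $\ve\in V\otimes H^1(-A)$ be its class, and let $V_\ve\subset V$ be the smallest subspace with $\ve\in V_\ve\otimes H^1(-A)$. The map $E/(V_\ve\otimes\SO)\to A$ has a splitting, which is unique because $\operatorname{Hom}(A,\SO)=0$. We call its preimage in $E$ the \emph{core}. It is a subbundle of rank $\dim V_\ve+1$.

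Each $\Gamma_i$ is a fiber of a map which forgets a marked point of $S$. Hence $E=\Omega^1_S(\log\partial S)|_{\Gamma_i}$ is an extension \eqref{ext}, whose class is the Kodaira-Spencer map. For $i\ge1$ we have $A=K_C$ and $V_\ve=H^0(2K_C)$, and the core is the cotangent bundle of the factor $\SM_{g-i,1}$. Its rank is $3(g-i)-2$. For $i=0$ we have $A=K_C+q$, of degree $2g-3$, and $V_\ve=V=H^0(2K_C+q)$. In this case the core is all of $E$, of rank $3g-4$.

\subsection{Extension of fibrations to the frontier}

\begin{lem}\label{core}
Let $E$ be as in \eqref{ext}, and let $G\supset E$ be a vector bundle with $G/E\cong\SO$. Every subsheaf $U\subset G$ has $\deg U\le\deg A$. If equality holds, then $U$ contains the core of $E$.
\end{lem}

\begin{proof}
The filtration $V\otimes\SO\subset E\subset G$ induces a filtration of $U$ whose quotients are subsheaves of $V\otimes\SO$, $A$ and $\SO$. Their degrees are at most $0$, $\deg A$ and $0$. This gives the inequality.

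Suppose equality holds. A subsheaf of degree zero of a trivial bundle is constant, so $U\cap(V\otimes\SO)=V'\otimes\SO$ for a subspace $V'$. Also $U\cap E$ maps onto $A$. Thus $U\cap E$ is the preimage of a splitting of $E/(V'\otimes\SO)\to A$, and so $V'\supset V_\ve$. The core also determines a splitting of this map. The splitting is unique, so the core lies in $U$.
\end{proof}

\begin{lem}\label{frontier}
Let $W\subset\Omega$ be a saturated subsheaf of rank $p>0$, and write $\det W=x\lambda-\sum b_i\delta_i$. Then $b_i\le1$ for every $i$. If $p\le3g-5$ and $x\ge0$, then $b_i\le0$ for every $i$.
\end{lem}

\begin{proof}
The coefficients are integers by (P1). Being saturated, $W$ is a subbundle outside codimension two, and in particular at a general point of each $\Delta_i$. Let $\Gamma$ be a general member of one of our families of test curves. Then $W$ determines a subbundle $W_\Gamma\subset\Omega|_\Gamma$ of rank $p$. The map $\det W\to\bigwedge^p\Omega$ restricts to a nonzero map $(\det W)|_\Gamma\to\det W_\Gamma$, so
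$$\det W\cdot\Gamma\le\deg W_\Gamma .$$
By \eqref{res}, Lemma~\ref{core} applies to $G=\Omega|_{\Gamma_i}$.

For $i\ge1$ it gives $b_i\deg K_C\le\deg K_C$. So $b_i\le1$, and if $b_i=1$ then at a general point of $\Delta_i$ the fiber of $W$ contains the cotangent space of $\SM_{g-i,1}$. For $2\le i\le g-2$ we may apply this to both factors, and $b_i=1$ forces
$$p\ge(3(g-i)-2)+(3i-2)=3g-4 .$$

For $i=0$ it gives $(2g-2)b_0-b_1\le2g-3$. Since $b_1\le1$, we get $b_0\le1$. If $b_0=1$ then equality holds, so $W_{\Gamma_0}$ contains the core and again $p\ge3g-4$.

Now let $p\le3g-5$ and $x\ge0$. We have shown that $b_i\le0$ for all components other than $\Delta_1$. Suppose $b_1=1$. The cotangent space of $\SM_{g-1,1}$ has dimension $3g-5$, so it equals the fiber of $W$ at a general point of $\Delta_1$. Along $\Gamma_*$ the pointed curve of genus $g-1$ is constant, so $W_{\Gamma_*}$ is trivial. Therefore
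$$x-12b_0+1=\det W\cdot\Gamma_*\le0,$$
which is impossible since $x\ge0$ and $b_0\le0$.
\end{proof}

The next two lemmas concern the part of the frontier where marked points collide. Let $C$ be a smooth curve of genus $g$, and let $C^k_\circ$ be the complement of the diagonals in $C^k$.

\begin{lem}\label{collide}
Let $A_1,\dots,A_k$ be line bundles on $C$, and let $s$ be a nonzero algebraic section of $A_1\boxtimes\dots\boxtimes A_k$ over $C^k_\circ$. Then $\sum\deg A_j\ge0$. If equality holds, every $A_j$ is trivial and $s$ is constant.
\end{lem}

\begin{proof}
We use induction on $k$. If $s$ has no pole along any diagonal, as is the case when $k=1$, then it lies in $\bigotimes H^0(A_j)$ and both statements are clear. Otherwise we may suppose $s$ has a pole of order $r\ge1$ along $D_{12}\cong C^{k-1}$. The normal bundle of $D_{12}$ is $-K_C$, pulled back from the merged factor. So the leading coefficient of $s$ is a nonzero section of
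$$(A_1+A_2-rK_C)\boxtimes A_3\boxtimes\dots\boxtimes A_k$$
over $C^{k-1}_\circ$. By induction $\sum\deg A_j\ge r(2g-2)>0$.
\end{proof}

\begin{lem}\label{small}
Let $Z$ be an effective divisor on $C^k$ whose class is tautological. If $K_{C^k}-Z$ is big, then $Z$ is supported on the diagonals.
\end{lem}

\begin{proof}
Write the class of $Z$ as in \eqref{taut}, with $m_{lj}=m_{jl}$. For $J\subset\{1,\dots,k\}$, fix the coordinates outside $J$ at general values to obtain a slice $C^J$. On $C^J_\circ$ the line bundle of $Z$ is the restriction of an exterior product of total degree
$$d_J=(2g-2)\sum_{j\in J}c_j+\mu_J,\qquad\text{where}\quad\mu_J=\sum_{j\in J,\ l\notin J}m_{jl}.$$
Lemma~\ref{collide} gives $d_J\ge0$. This also holds for empty $J$.

Suppose $Z$ meets $C^k_\circ$. Then the same lemma gives $\sum c_j>0$, so the set $J=\{j:c_j\ge1\}$ is nonempty. On its complement $J'$ the integers $c_l$ are at most $0$. Hence
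$$\mu_J=\mu_{J'}\ge d_{J'}\ge0,$$
and so $d_J\ge(2g-2)|J|$. Thus on $C^J_\circ$ the bundle $K_{C^k}-Z$ comes from an exterior product of total degree at most $0$. By Lemma~\ref{collide}, none of its positive multiples has two independent sections on the slice. But a big line bundle is big on a general slice.
\end{proof}

\section{Proof of Theorem A}

We may take $Y$ smooth and projective. Let $p=\dim Y$, and regard $f$ as a rational map on $X_n$. If $f$ is constant on the general coordinate curve in some direction, then it factors through the map forgetting that point. Repeating this, we reach a factorization $f=F\circ\pi$ in which either $k=0$, or $F$ is nonconstant on the general coordinate curve in each of the $k$ directions. The following claim and (P3) settle the first case.

\begin{claim}\label{closed}
Let $F:M_g\rat Y$ be dominant, with $Y$ of positive Kodaira dimension. Then $p\ge3g-4$. If $\lambda-\delta$ is big, then $p=3g-3$.
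\end{claim}

\begin{proof}
On $\OM_g$ the map $F$ is defined outside codimension two. Let $W\subset\Omega$ be the saturated subsheaf of rank $p$ which agrees generically with $F^*\Omega^1_Y$, and write $\det W=x\lambda-\sum b_i\delta_i$. Outside codimension two there is a nonzero map $F^*K_Y\to\det W$. So $H^0(rK_Y)$ injects into $H^0(r\det W)$ for all $r\ge1$.

For some $r$, then, $r\det W$ has two independent sections. A suitable combination of them vanishes at one point of $M_g$ and not at another. On an irreducible complete curve in $M_g$ through these two points, $\det W$ has positive degree. By (P2), $x\ge1$.

Suppose $p<3g-3$. Since $\det W\subset\bigwedge^p\Omega$, it is not big. If $p\le3g-5$, Lemma~\ref{frontier} shows that $\det W$ is the sum of $x\lambda$ and an effective class, so it is big. Hence $p=3g-4$. In this case we write
$$\det W=(\lambda-\delta)+(x-1)\lambda+\sum(1-b_i)\delta_i .$$
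By Lemma~\ref{frontier} the coefficients $1-b_i$ are nonnegative, so $\lambda-\delta$ cannot be big.
\end{proof}

It remains to prove the following.

\begin{prop}
Let $k\ge1$, let $Y$ be of general type, and let $F:X_k\rat Y$ be dominant and nonconstant on the general coordinate curve in each direction. Then $F$ is generically finite.
\end{prop}

\begin{proof}
Since $F$ is defined outside codimension two, $F^*K_Y$ extends to a line bundle $L$ on $X_k$, and pullback of forms extends to a map $\eta:L\to\Omega^p_{X_k}$. Fix a general fiber $P=C^k$, and let $Q=H^0(2K_C)$ be the cotangent space of $M_g$ at $C$. Sections of a multiple of $L$ define the composition of $F$ with a birational pluricanonical map of $Y$. Hence $L$ has positive degree on the coordinate curves of $P$.

The sequence
$$0\to Q\otimes\SO_P\to\Omega^1_{X_k}|_P\to\bigoplus_j\omega_j\to0$$
gives a filtration of $\Omega^p_{X_k}|_P$. Its graded pieces are direct sums of the bundles $\omega_I\otimes\bigwedge^{p-|I|}Q$, where $I\subset\{1,\dots,k\}$ and $\omega_I=\sum_{j\in I}\omega_j$. The map $\eta$ induces a nonzero map from $L|_P$ to one of them, so that $\omega_I-L$ is effective. If some $j$ were not in $I$, then $\omega_I-L$ would have negative degree on the coordinate curves in direction $j$, which cover $P$. Therefore $I=\{1,\dots,k\}$. That is, $p\ge k$ and the component
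$$\beta\in H^0(P,K_P-L)\otimes{\textstyle\bigwedge^{p-k}}Q$$
of $\eta$ involving all of $dx_1,\dots,dx_k$ is nonzero.

At a general point, $\ker dF$ consists of the vectors whose contraction with $\eta$ is zero. As $\beta\ne0$, no nonzero vector tangent to $P$ has this property. So $F|_P$ is generically finite onto its image, and $L|_P$ is big.

Now Lemma~\ref{small} applies to the divisor of any nonzero section of $K_P-L$. Such a section therefore has no zero in $C^k_\circ$, and it follows that $H^0(P,K_P-L)$ has dimension one. Thus
$$\beta=s\otimes\alpha,\qquad0\ne\alpha\in{\textstyle\bigwedge^{p-k}}Q,$$
where $s$ vanishes only along diagonals.

Let $\Xi\subset Q^*=H^1(T_C)$ be the space of vectors whose contraction with $\alpha$ is zero. Its dimension is at most $3g-3-(p-k)$. At a general point of $P$ the space $\ker dF$ has exactly this dimension, and it projects injectively to $Q^*$. If $v\in\ker dF$ projects to $\nu$, then the component of $\iota_v\eta=0$ involving all the $dx_j$ says that $\iota_\nu\alpha=0$. So $\ker dF$ projects isomorphically onto $\Xi$, and the Proposition follows from the next claim.

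\begin{claim}
$\Xi=0$.
\end{claim}

Let $\nu\in\Xi$. Its lift to $\ker dF$ is a rational vector field along $P$. In local product coordinates on $X_k$ it has the form $\nu+\sum u_j\,\partial/\partial x_j$. Contract it with $\eta$ and take the component whose $dx$-part is $dx_2\wedge\dots\wedge dx_k$. This component is $\pm u_1s\,\alpha$ plus a holomorphic term, and it vanishes. So $u_1s$ is holomorphic.

Restrict to the coordinate curve $C$ on which $x_2,\dots,x_k$ are fixed and general. There $s$ has a divisor $Z=\sum_{l\ge2}a_lx_l$, with $a_l\ge0$ independent of the $x_l$. Its degree is
$$d=(K_P-L)\cdot C<2g-2 .$$
The field $\nu+u_1\,\partial/\partial x_1$ is a meromorphic lift of $\nu$ to the universal curve along $C$, with poles bounded by $Z$. Hence the Kodaira-Spencer class $\nu$ maps to zero in $H^1(T_C+Z)$. By Serre duality, $\nu$ annihilates $H^0(2K_C-Z)$. If $d=0$ we are done.

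Otherwise, since $d<2g-2$, the spaces $H^0(2K_C-Z)$ form a vector bundle as $(x_2,\dots,x_k)$ ranges over $C^{k-1}$. So $\nu$ annihilates all of them, and we may put every $x_l$ equal to one point $y$. Write $Q_r(y)=H^0(2K_C-ry)$. We have found that $\nu$ annihilates $Q_d(y)$ for all $y$.

Suppose $1\le r\le d$ and $\nu$ annihilates $Q_r(y)$ for general $y$. By Riemann-Roch, near a general $y$ we can choose $q_y\in Q_r(y)$, holomorphic in $y$, with a zero of order exactly $r$ at $y$. Then $\partial q_y/\partial y$ is annihilated by $\nu$ and has a zero of order exactly $r-1$ at $y$. Together with $Q_r(y)$ it spans $Q_{r-1}(y)$. Descending on $r$, we find that $\nu$ annihilates $Q_0(y)=Q$. So $\nu=0$.
\end{proof}

This finishes the proof of Theorem A.

\section{Proof of Theorem B}

Compose $f$ with the projection to $M_h$, which is of general type, and write the result as $F\circ\pi$ by Theorem A. Since $3h-3\ne3g-4$, the map $F:M_{g,k}\rat M_h$ is generically finite. Thus $k=3(h-g)$, and $g\le h$.

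Suppose $g=h$. Then $F$ is a dominant self-map of a variety of general type, so it is birational. This is the assertion for $m=0$. If $m\ge1$, then $f$ maps a general fiber $C^n$ dominantly to $(C')^m$, where $C'=F(C)$. Each component $C^n\rat C'$ is nonconstant on the general coordinate curve in some direction. By Riemann-Hurwitz it restricts there to an isomorphism $C\to C'$. As $C$ has no automorphisms, the component is the corresponding projection. The $m$ projections are distinct because $f$ is dominant.

We must still exclude $k\ge1$ when $h$ is large. We will pull back a divisor of class $4\lambda$ and apply Lemma~\ref{small}. The pullback may have fractional coefficients, because $\OM_h$ is a stack, and the next lemma controls them.

Let $\sigma$ be an automorphism of a stable curve. Write its eigenvalues on the cotangent space of the deformation space as $\exp(2\pi i\theta_j)$ with $0\le\theta_j<1$, and put $\age(\sigma)=\sum\theta_j$.

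\begin{lem}\label{age}
There is an absolute constant $e_0$ such that every $\sigma$ with $\age(\sigma)<2$ has order at most $e_0$.
\end{lem}

\begin{proof}
The cotangent space contains one line for each node, and $\sigma$ permutes these lines. The quotient by their sum is $\bigoplus H^0(2K_B+N_B)$. Here $B$ runs over the components of the normalization, and $N_B$ is the preimage of the nodes. An orbit of $r$ nodes contributes all the $r$-th roots of some number as eigenvalues, and so at least $(r-1)/2$ to the age. Hence $r\le4$. It follows that $\tau=\sigma^{24}$ preserves every $B$ and fixes $N_B$ pointwise. Also $\age(\tau)<48$.

The action of $\tau$ on $H^0(2K_B+2N_B)/H^0(2K_B+N_B)$ is trivial. So the numbers $\theta_j$ for its action on $H^0(2K_B+2N_B)$ have sum less than $48$. Suppose $\tau$ has an eigenvalue of order $a$ on
$$H^1(B\setminus N_B,\mathbb C)\cong H^0(K_B+N_B)\oplus\overline{H^0(K_B)} .$$
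Then all primitive $a$-th roots of unity occur, and some number $r\ge\varphi(a)/2$ of distinct ones occur on $H^0(K_B+N_B)$, where $\varphi$ is Euler's function. Multiplying by a fixed eigenvector in $H^0(K_B+N_B)$ gives $r$ distinct eigenvalues on $H^0(2K_B+2N_B)$, all in one coset of the $a$-th roots of unity. Therefore $r(r-1)/2a<48$. As $\varphi(a)^2/a\to\infty$, this bounds $a$.

Thus a bounded power of $\tau$ acts trivially on every $H^1(B\setminus N_B)$. Each $B\setminus N_B$ has negative Euler characteristic, so that power is the identity by the Lefschetz formula.
\end{proof}

The theta series of the $E_8$ lattice is a Siegel modular form of weight $4$ with constant term $1$. It gives a section of $4\lambda$ on $\OM_h$, which is nonzero at the curves all of whose components are rational. Let $\Theta$ be its divisor. Regard $F$ as a rational map from $X_k$ to the coarse space $\overline M_h$. Then $F^*\Theta$ and $F^*\Delta$ are effective $\mathbb Q$-divisors on $X_k$, and the Jacobian of $F$ defines a $\mathbb Q$-divisor $R$ of class $K_{X_k}-F^*(13\lambda-2\delta)$. Put
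$$R'=R+2e_0F^*\Delta+F^*\Theta .$$

\begin{claim}
If $h\ge2e_0+2$, then $R'$ is effective, and every component of $F^*\Theta$ has coefficient at least $1$ in $R'$.
\end{claim}

\begin{proof}
Let $D\subset X_k$ be a prime divisor. Take coordinates $(u,y)$ at a general point of $D$, with $D=\{u=0\}$, and let $C_0$ be the image of this point. Near $C_0$, the space $\overline M_h$ is the quotient of the deformation space by $\operatorname{Aut}(C_0)$. The points with $u\ne0$ map to smooth curves without automorphisms, so a loop around $D$ has a monodromy $\sigma\in\operatorname{Aut}(C_0)$. Let $e$ be its order. After the substitution $u=w^e$, the map $F$ lifts to an equivariant holomorphic map to the deformation space.

If $e=1$, the coefficients of $D$ in $R$, $F^*\Delta$ and $F^*\Theta$ are nonnegative integers, and there is nothing to prove.

Let $e>1$. Choose coordinates $z_j$ on the deformation space which diagonalize $\sigma$. By equivariance the pullback of $z_j$ is divisible by $w^{e\theta_j}$. So the pullback of $\bigwedge dz_j$ is a holomorphic multiple of $w^{e\age(\sigma)}(du/u)\wedge dy$. Hence $D$ has coefficient at least $\age(\sigma)-1$ in $R$. If $\age(\sigma)\ge2$ we are done.

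If $\age(\sigma)<2$, then $e\le e_0$ by Lemma~\ref{age}, so fewer than $2e_0$ of the $\theta_j$ are nonzero. Smooth curves with automorphisms have codimension at least $h-2\ge2e_0$, so $C_0$ is singular. Therefore $D$ has coefficient at least $1/e_0$ in $F^*\Delta$, and at least $-1+2=1$ in $R'$.
\end{proof}

By construction
$$K_{X_k}-R'\sim_{\mathbb Q}F^*\bigl(9\lambda-(2e_0+2)\delta\bigr).$$
By (P3), the class in parentheses is big when $h$ is large. Since $F$ is generically finite, its pullback is big on a general fiber $P=C^k$, and so is the pullback of $\lambda$.

Let $Z$ be the restriction to $P$ of the reduced support of $F^*\Theta$. Its class is tautological, and by the Claim $K_P-Z$ is big. Lemma~\ref{small} shows that $Z$ is supported on the diagonals. By Lemma~\ref{collide} every regular function on $C^k_\circ$ is constant, so for $k\ge1$ no divisor supported on the diagonals is big. This contradicts the bigness of $F^*\Theta|_P$. Hence $k=0$ and $g=h$, which proves Theorem B.

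\end{document}
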